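\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Pro}{Proposition}
\numberwithin{equation}{section}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cH}{\mathcal{H}}

\title[Nodal sets]{Lower bounds for nodal sets from the three ball inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Suppose that $u$ is a real eigenfunction on a smooth closed Riemannian manifold $M$ of
dimension $n$, so that
\begin{equation}
  \Delta u=-\lambda\,u \qquad\text{with } \lambda>0\,.
\end{equation}
The size of its \emph{nodal set} $\{u=0\}$ is measured by the Hausdorff measure $\cH^{n-1}$.

This note gives an elementary proof of the following theorem of Colding and Minicozzi,
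\cite{CM}:

\begin{Thm}\label{t:main}
There is a constant $c_M>0$, depending only on $M$, such that
\begin{equation}\label{e:main}
  \cH^{n-1}(\{u=0\})\geq c_M\,\lambda^{\frac{3-n}{4}}\,.
\end{equation}
\end{Thm}

The argument loses no power of $\lambda$, and what we actually prove is the sharp bound
\begin{equation}\label{e:sharp}
  \cH^{n-1}(\{u=0\})\geq c_M\,\sqrt{\lambda}\,.
\end{equation}
This implies \eqref{e:main}, since $\frac12\geq\frac{3-n}{4}$ and the positive eigenvalues
are bounded away from zero.

\vskip2mm
The proof in \cite{CM} rests on Sogge's $L^p$ estimates, \cite{S1}. Other proofs were found
by Hezari and Sogge, \cite{HS}, Sogge and Zelditch, \cite{SZ}, and Steinerberger, \cite{St}.
The shortest, \cite{SZ}, combines an integral identity on the nodal set with the asymptotics
of a reproducing kernel (lemma 5.1.3 in \cite{S2}), which come from a parametrix for the wave
equation and stationary phase. Each of these proofs gets its exponent from an estimate that
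requires a parametrix.

\vskip2mm
The bound \eqref{e:sharp} was conjectured by Yau. It is due to Br\"uning, \cite{B}, and Yau
for surfaces, to Donnelly and Fefferman, \cite{DF}, for analytic metrics, and to Logunov,
\cite{L2}, in general. Logunov's proof builds on the multiscale combinatorics of \cite{L1}.
For harmonic functions on Euclidean space, Wang, \cite{W}, recently replaced the combinatorics
by integral bounds for the logarithmic gradient. His argument uses holomorphic extension
along lines, which a smooth metric does not provide.

\vskip2mm
We need no parametrix, $L^p$ estimate, regularity of the nodal set, combinatorics or complex
analysis. The only results quoted are the gradient estimate, the mean value inequality, and
the comparison theorems for small balls. From section 7 of \cite{L2} we take the idea, also
used in \cite{W}, of looking at a ball where the density of the nodal set is almost minimal.
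In that ball, the nodal set has tubular neighborhoods of small volume. The new step is
Proposition \ref{p:double}, where two applications of the three ball inequality show that
this forces bounded growth. Bounded growth then gives a definite amount of nodal set.

\section{Passing to a harmonic function}

We scale the metric once so that the sectional curvatures lie in
$[-\frac1{100},\frac1{100}]$ and the injectivity radius is at least $10$. Normal coordinates
on balls of radius $4$ are then uniformly bi-Lipschitz. Enlarging the metric further preserves
these conditions. Unless we say otherwise, $c$, $C$ and the constants in $O(\cdot)$ are
positive and depend only on $n$.

As in \cite{L2}, we work on $M\times\RR$ with the harmonic function
$h=u\,\e^{\sqrt\lambda\,z}$, where $z$ is the coordinate on $\RR$. Its zero set
$Z=\{u=0\}\times\RR$ is not empty because $\int_M u=0$. We may assume that
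$\cH^{n-1}(\{u=0\})<\infty$, so $Z$ has no interior. For $x\in M\times\RR$, set
\begin{equation}
  S(x,r)=\sup_{B_r(x)}|h| \qquad\text{and}\qquad \delta(x)=\min\{1,\dist(x,Z)\}\,.
\end{equation}

The gradient estimate, \cite{CY}, states that $|\nabla\log v|(x)\leq C/r$ whenever $v$ is
positive and harmonic on $B_r(x)$ with $r\leq1$. Integrating it gives the Harnack inequality.
Applied to $\pm h$, it gives
\begin{equation}\label{e:grad}
  \sqrt\lambda\leq\big|\nabla\log|h|\big|\leq\frac{C_0}{\delta}
  \qquad\text{away from } Z\,,
\end{equation}
where the first inequality holds since $\partial_z\log|h|=\sqrt\lambda$.

\vskip2mm
Both lemmas in this section are classical, and are proved here to keep the note
self-contained. The first is the three ball inequality. It follows from the monotonicity of the
frequency, which goes back to Agmon, Almgren, and Garofalo and Lin; see \cite{GL}.

\begin{Lem}\label{l:three}
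There is $A=A(n)\geq2$ such that, for $0<s\leq r$ and $A\,r\leq R\leq1$,
\begin{equation}\label{e:three}
  S(x,r)\leq C\,S(x,s)^{1-\beta}\,S(x,R)^{\beta}\,,
  \qquad\text{where }\ \beta=\frac{\log(A\,r/s)}{\log(R/s)}\,.
\end{equation}
Moreover, $S(x,2r)\leq D_u\,S(x,r)$ for all $x$ and all $r\leq1$, where $D_u<\infty$ may
depend on $u$.
\end{Lem}

\begin{proof}
For balls centered at $x$ with radius $t\leq4$ and outward normal $\nu$, define
\begin{equation}
  H(t)=t^{-n}\int_{\partial B_t}h^2\,,\qquad
  E(t)=t^{1-n}\int_{B_t}|\nabla h|^2=t^{1-n}\int_{\partial B_t}h\,h_\nu\,.
\end{equation}
Both are positive, since $h$ is not constant on any ball. Let $d$ be the distance to $x$ and
$Y=\nabla d^2/2$. Hessian comparison gives $\nabla Y=\mathrm{Id}+O(d^2)$. Differentiating $H$,
and applying the divergence theorem to $|\nabla h|^2\,Y-2\langle Y,\nabla h\rangle\nabla h$,
we get
\begin{equation}
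  t\,H'=2E+O(t^2)\,H\,,\qquad
  t\,E'=2\,t^{2-n}\int_{\partial B_t}h_\nu^2+O(t^2)\,E\,.
\end{equation}
By Cauchy-Schwarz, $t\,E'\geq2E^2/H-C\,t^2E$. Thus, if $U=E/H$, then $\e^{b\,t}\,U(t)$ is
non-decreasing for some $b=b(n)>0$, and
\begin{equation}\label{e:logH}
  \log\frac{H(t_2)}{H(t_1)}=2\int_{t_1}^{t_2}U\,\frac{dt}{t}+O(1)\,.
\end{equation}
In particular, $H(t_1)\leq C\,H(t_2)$ for $t_1\leq t_2$. The mean value inequality
$S(x,t)^2\leq C\,t^{-n-1}\int_{B_{2t}}h^2$ (theorem 1.2 in \cite{LS}) therefore gives
\begin{equation}\label{e:HS}
  c\,H(t)\leq S(x,t)^2\leq C\,H(2t)\qquad\text{for } t\leq2\,.
\end{equation}
It follows that $S(x,2r)\leq C\,\e^{C\,U(4)}\,S(x,r)$ for $r\leq1$. As a function of $x$,
$U(4)$ is continuous and independent of $z$, hence bounded. This is the second claim.

For the first, let $d\mu=\e^{-b\,t}\,dt/t$ and $A=2\,\e^{b}$. Since
$\mu[s,2r]\leq\log(2r/s)$ and $\mu[s,R]\geq\log(R/s)-b$, the monotonicity of $\e^{b\,t}\,U$
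gives
\begin{equation}
  \frac{\int_s^{2r}U\,dt/t}{\int_s^{R}U\,dt/t}\leq\frac{\mu[s,2r]}{\mu[s,R]}
  \leq\frac{\mu[s,2r]+b}{\mu[s,R]+b}\leq\beta\,.
\end{equation}
So $H(2r)\leq C\,H(s)^{1-\beta}H(R)^\beta$ by \eqref{e:logH}, and \eqref{e:HS} gives
\eqref{e:three}.
\end{proof}

The second lemma turns a growth bound into nodal volume.

\begin{Lem}\label{l:area}
If $x\in Z$, $r\leq1$ and $S(x,2r)\leq D\,S(x,r)$, then
\begin{equation}
  \cH^n(Z\cap B_{2r}(x))\geq c\,(r/D)^n\,.
\end{equation}
\end{Lem}

\begin{proof}
Normalize $h$ so that $S(x,r)=1$, and let $P=\sup_{B_{3r/2}(x)}h$. Since $h(x)=0$, the Harnack
inequality gives $0\leq P-h\leq C\,P$ on $B_r(x)$, and so $P\geq c$. The gradient estimate for
$2D-h$ gives $|\nabla h|\leq C\,D/r$ on $B_{7r/4}(x)$. Hence, in normal coordinates at $x$,
there is a Euclidean ball of radius $c\,r/D$ in $B_{2r}(x)$ on which $h>0$. Replacing $h$ by
$-h$ gives one on which $h<0$. Every segment from one ball to the other meets $Z$. Thus, the
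projection of $Z\cap B_{2r}(x)$ along the line through their centers contains an
$n$-dimensional disk of radius $c\,r/D$.
\end{proof}

\section{Growth estimates on a ball of least density}

The key estimate bounds the growth of $h$ using only the volumes of the tubular neighborhoods
of $Z$:

\begin{Pro}\label{p:double}
Given $K$, there is $D=D(n,K)$ with the following property. If $p\in Z$ and
\begin{equation}\label{e:thin}
  \Vol\big(B_1(p)\cap\{\delta<s\}\big)\leq K\,s\qquad\text{for all } 0<s\leq1\,,
\end{equation}
then $S(p,\frac12)\leq D\,S(p,\frac14)$.
\end{Pro}

Let us first see how the theorem follows.

\begin{proof}[Proof of Theorem \ref{t:main}]
Define the least density of $Z$ by
\begin{equation}
  \theta=\inf\big\{\,r^{-n}\,\cH^n(Z\cap B_r(x))\ \big|\ x\in Z,\ 0<r\leq1\,\big\}\,.
\end{equation}
Lemma \ref{l:area} with $D=D_u$ shows that $\theta>0$. Covering $\{u=0\}$ by small balls, and
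cutting the cylinder over each ball into pieces about as long as they are wide, gives
\begin{equation}\label{e:prod}
  \cH^n\big(Z\cap\{|z|<r\}\big)\leq C\,r\,\cH^{n-1}(\{u=0\})\,.
\end{equation}
In particular, $\theta<\infty$. We claim that $\theta\geq c$.

Choose one of the balls $B_r(p)$ in the infimum whose density is at most $2\theta$. For this
paragraph only, enlarge the metric so that this ball becomes $B_3(p)$. Given $s\leq1$, let
$x_1,\dots,x_N$ be a maximal $2s$-separated subset of $Z\cap B_2(p)$. The balls $B_s(x_i)$ are
disjoint and lie in $B_3(p)$, so
\begin{equation}\label{e:count}
  N\,\theta\,s^n\leq\cH^n(Z\cap B_3(p))\leq2\,\theta\,3^n\,.
\end{equation}
The unknown $\theta$ cancels, leaving $N\leq C\,s^{-n}$. The balls $B_{3s}(x_i)$ cover
$B_1(p)\cap\{\delta<s\}$ and each has volume at most $C\,s^{n+1}$, so \eqref{e:thin} holds with
$K=K(n)$. Proposition \ref{p:double} and Lemma \ref{l:area} now give
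$\cH^n(Z\cap B_{1/2}(p))\geq c$. The claim follows from the second inequality in
\eqref{e:count}.

Finally, set $r=\min\{1,C_0\,\lambda^{-1/2}\}$ and let $y_1,\dots,y_k$ be a maximal
$2r$-separated subset of $\{u=0\}$. If $r<1$, then the balls $B_{3r}(y_i)$ cover $M$ by
\eqref{e:grad}, so $k\geq c_M\,r^{-n}$. If $r=1$, then this holds because $k\geq1$. The balls
of radius $r$ about the points $(y_i,0)$ are disjoint, so the claim and \eqref{e:prod} give
\begin{equation}
  c\,c_M\leq k\,\theta\,r^n\leq C\,r\,\cH^{n-1}(\{u=0\})\,.
\end{equation}
Since $r\leq C_0\,\lambda^{-1/2}$, this proves \eqref{e:sharp}, and hence the theorem.
\end{proof}

\subsection{Proof of the growth estimate}

The idea is to follow $\log|h|$ outward from $p$ in steps of length $s$. On an average ray,
\eqref{e:thin} allows only a bounded number of steps next to $Z$. If $\log|h|$ is at most $L$,
then each of these adds roughly $L/\log\frac1s$ at most, by the three ball inequality. By
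\eqref{e:grad}, all of the other steps together add roughly $\log\frac1s$. Taking
$\log\frac1s$ near $\sqrt L$ bounds the average of $\log|h|$ by a multiple of $\sqrt L$.
A second use of the three ball inequality leads from the average back to $L$.

Growth is also followed along lines, near a point where it is stable, in sections 4 and 6 of
\cite{L2}. We find such a point by the familiar device of maximizing against a power of the
distance to the boundary.

\begin{proof}[Proof of Proposition \ref{p:double}]
In this proof, constants may also depend on $K$. Normalize $h$ so that $S(p,\frac14)=1$ and set
\begin{equation}
  w=\log\max\{|h|,1\}\,,\qquad W(x,r)=\sup_{B_r(x)}w\,.
\end{equation}
Then $w=0$ on $B_{1/4}(p)$, and we must bound $w$ on $B_{1/2}(p)$. Since $W\geq0$, the three
ball inequality \eqref{e:three} gives
\begin{equation}\label{e:W}
  W(x,r)\leq W(x,s)+\beta\,W(x,R)+C\,.
\end{equation}

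Write $|x|=\dist(x,p)$, and set $a=(2n+2)(2n+3)$ and $\epsilon=\frac1{4n+4}$. Let
$q\in B_1(p)$ maximize $(1-|x|)^a\,w(x)$ and define
\begin{equation}
  L=w(q)\,,\qquad R=\eta\,(1-|q|)\,,\qquad \Omega=B_{|q|+R}(p)\subset B_1(p)\,,
\end{equation}
where $\eta=\eta(n,K)\in(0,\frac1{16})$ is small. By the choice of $q$,
\begin{equation}\label{e:stable}
  W(x,R)\leq(1-2\eta)^{-a}\,L\leq(1+\epsilon)\,L\qquad\text{for } x\in\Omega\,,
\end{equation}
and $w\leq(2/\eta)^a\,R^aL$ on $B_{1/2}(p)$. So it suffices to show that $R^aL\leq C$. We may
assume that $R^aL\geq(\log2A)^2>1$, which gives $\sqrt L\geq\log 2A$ and
$\sqrt L\geq\frac1R$.

\vskip2mm
\emph{Step 1: The integral of $w$.} Set $s=R\,\e^{-\sqrt L}$ and
\begin{equation}
  F(x)=W(x,2s)-W(x,s)\geq0\,.
\end{equation}
For the radii $s$, $2s$ and $R$, we have $\beta=(\log2A)/\sqrt L\leq1$. Thus, \eqref{e:W} and
\eqref{e:stable} give $F\leq C\sqrt L$ on $\Omega$. Where $\delta\geq4s$, we also have
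$F\leq C\,s/\delta$ by \eqref{e:grad}. Using \eqref{e:thin} on $\{\delta<4s\}$, we get
\begin{equation}\label{e:F}
  \frac1s\int_\Omega F\leq C\sqrt L+C\int_{\Omega\cap\{\delta\geq4s\}}\frac1\delta
  \leq C\sqrt L+C\log\frac1s\leq C\sqrt L\,.
\end{equation}
The second inequality holds because, again by \eqref{e:thin}, each set
$\{2^{-j-1}\leq\delta<2^{-j}\}$ contributes at most $2K$ to the integral of $1/\delta$.

Let $\gamma$ be a unit speed geodesic from $p$ and put $g(t)=W(\gamma(t),s)$. Then $g=0$ on
$[0,s]$. Moreover, $g(t+s)-g(t)\leq F(\gamma(t))$, since
$B_s(\gamma(t+s))\subset B_{2s}(\gamma(t))$. Hence, for $0<\rho<|q|+R$,
\begin{equation}
  s\,w(\gamma(\rho))\leq\int_\rho^{\rho+s}g\,dt=\int_0^\rho\big(g(t+s)-g(t)\big)\,dt
  \leq\int_0^{|q|+R}F(\gamma(t))\,dt\,.
\end{equation}
Integrate this over $\rho$ and over the directions $\gamma'(0)$. The volume density in polar
coordinates is bounded above on $\Omega$ and bounded below outside $B_{1/8}(p)$, while $F=0$
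on $B_{1/8}(p)$. Therefore, by \eqref{e:F},
\begin{equation}\label{e:L1}
  \int_\Omega w\leq\frac Cs\int_\Omega F\leq C\sqrt L\,.
\end{equation}

\vskip2mm
\emph{Step 2: The value of $w$ at $q$.} Set $\sigma=R^{2n+3}$. Since $R\leq\eta$ is small,
\begin{equation}
  \Vol(B_{R^2}(q))\geq c\,R^{2n+2}>2K\sigma\,.
\end{equation}
So \eqref{e:thin} provides $y\in B_{R^2}(q)$ with $\delta(y)\geq2\sigma$. The ball
$B_\sigma(y)$ lies in $\Omega$, and $w$ oscillates by at most $C$ on it by \eqref{e:grad}.
Thus, \eqref{e:L1} gives
\begin{equation}\label{e:small}
  W(y,\sigma)\leq C+C\,\sigma^{-n-1}\int_\Omega w\leq C\,R^{-a/2}\sqrt L\,.
\end{equation}
Now apply \eqref{e:W} at $y$ with the radii $\sigma$, $R^2$ and $R$. For small $\eta$ we have
$A\leq R^{-1/2}$, so that $\beta\leq\frac{2n+3/2}{2n+2}=1-\epsilon$. Since $q\in B_{R^2}(y)$,
\eqref{e:small} and \eqref{e:stable} give
\begin{equation}
  L\leq W(y,R^2)\leq C\,R^{-a/2}\sqrt L+(1-\epsilon^2)\,L\,.
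\end{equation}
Absorbing the last term on the left yields $R^aL\leq C$, as required.
\end{proof}

\end{document}
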